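\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\Bbbk}
\newcommand{\hb}{[[\hbar]]}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
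\newcommand{\cW}{\mathcal{W}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}

\title[Composition theorems for clean Lagrangian intersections]
{Composition and Kontsevich--Duflo type theorems for clean Lagrangian intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The simple deformation quantization modules along the Lagrangian submanifolds of a
holomorphic symplectic manifold form a category, which is regarded as a holomorphic
counterpart of the Fukaya category. Its morphism spaces are well understood. In this
paper, we compute its composition law for Lagrangians that intersect cleanly. Two
morphisms are composed by restricting them to the triple intersection, multiplying by the
square root Euler class of Wall's orthogonal bundle, and applying a Gysin map. The proof
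uses a Fedosov resolution along the triple intersection to reduce the problem to a
fiberwise computation in a Clifford algebra. Furthermore, we prove a Kontsevich--Duflo
type theorem for coherent sheaves: for compact K\"ahler Lagrangians $L_i$ with clean double
and triple intersections, the Yoneda algebra of $\bigoplus_i K_{L_i}^{1/2}$ is isomorphic
to a topological convolution algebra built on the cohomology of the intersections
$L_i\cap L_j$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In the 2000's, Kashiwara and Schapira discovered that deformation quantization attaches a
perverse sheaf to every pair of Lagrangian submanifolds $L_0,L_1$ of a holomorphic
symplectic manifold $X$. It is the complex of morphisms between two simple modules
$\cL_0,\cL_1$ supported on them \cite{KS08,KS12}. Such modules exist as soon as the
canonical bundles have square roots \cite{DS}. They form a category, which is expected to
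play the part of a Fukaya category of $X$.

The morphisms of this category have been studied extensively. Behrend--Fantechi \cite{BF}
introduced a de Rham differential on the $\sExt$ sheaves of a Lagrangian intersection.
Brav--Bussi--Dupont--Joyce--Szendr\H{o}i \cite{BBDJS} constructed a perverse sheaf of
vanishing cycles on $L_0\cap L_1$, and Gunningham--Safronov \cite{GS} identified it with
the sheaf of Kashiwara--Schapira. For compact K\"ahler Lagrangians meeting cleanly,
Mladenov \cite{Ml24,Ml26} computed the coherent $\Ext$ groups of the sheaves
$K_{L_i}^{1/2}$, identified the algebra of self-extensions of one such sheaf, and
established formality theorems. See Solomon--Verbitsky \cite{SV} for related results in
Floer theory.

Much less is known about \emph{composition}. On the side of vanishing cycles, Joyce's
conjecture (see \cite{AB} and, for a $K$-theoretic version, \cite{CO}) predicts a
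composition law given by a virtual class on the triple intersection. When everything is
smooth, the expected class is a square root Euler class in the sense of \cite{EG,OT}. On
the side of coherent sheaves, Stroppel--Webster \cite{SW} conjectured, for the components
of two-block Springer fibers, that the Yoneda algebra of the sheaves $K_{L_i}^{1/2}$ is a
topological convolution algebra. It is thus natural to ask whether the Yoneda product,
quantum or classical, is given by such a formula in general. As far as we know, this
question is open even for clean intersections. The difficulty is that the product cannot
be computed locally: on a general clean triple, it induces the zero map on the cohomology
sheaves of the quantum morphism complexes.

The main goal of this paper is to answer this question for clean intersections. Write
$L_{ij}=L_i\cap L_j$. A component $Z$ of $L_0\cap L_1\cap L_2$ has a codimension $r$ in
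$L_{02}$, and it carries an orthogonal bundle $W$ of some rank $w$, whose fibers were
introduced by Wall \cite{Wall}. We establish the following composition theorem:
\textsl{Once $\hbar$ is inverted, $\Ext^\bullet(\cL_i,\cL_j)$ is the cohomology of
$L_{ij}$ with coefficients in a local system of rank one, and the Yoneda product is}
\[ x\cdot x'=\sum_Z\hbar^{-r-\frac w2}\,\iota_{Z*}\big(x|_Z\cup x'|_Z\cup e(W)\big), \]
\textsl{where $e(W)$ is the square root Euler class and $\iota_{Z*}$ is the Gysin map of
$Z\subset L_{02}$.} No compactness or K\"ahler hypothesis is needed, and the quantization
of $X$ is arbitrary. See Theorem~\ref{thm:main}, where the coefficients are made precise.

Furthermore, we obtain a theorem in which quantization no longer appears:
\textsl{If the $L_i$ are compact and K\"ahler, with clean double and triple intersections,
then $\bigoplus_{i,j}\Ext^\bullet_{\cO_X}(K_{L_i}^{1/2},K_{L_j}^{1/2})$ is isomorphic, as
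a graded algebra, to the convolution algebra obtained by setting $\hbar=1$ in the formula
above.} See Theorem~\ref{thm:KD}. This is a statement of the same type as the
Kontsevich--Duflo theorem of complex geometry \cite{Kon}: an additive identification of a
Yoneda algebra with a geometric algebra can be corrected so as to become multiplicative.

Our approach follows the one that Liao--Sti\'enon--Xu \cite{LSX} applied to Lie pairs,
building on \cite{Fed,Dol}. They replace a geometric object by a Fedosov resolution and
apply a linearly equivariant local theorem in each fiber. They then show that the
correction produced by the Fedosov connection is a characteristic class. We carry out this
program along $Z$, with the three Lagrangians linearized in each fiber. Our local theorem
is an identity in a Clifford algebra, which takes the place of Kontsevich's formality
theorem, and a Pfaffian takes the place of the Todd cocycle. As in the algebraic index
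theorem \cite{NT}, the nonlinear part of the Fedosov connection becomes inner once $\hbar$
is inverted. It therefore disappears from the morphism complexes.

Several auxiliary ideas are borrowed. Our resolutions are quantum versions of the Clifford
matrix factorizations of \cite{BEH}, and the Pfaffian arises as it does in \cite{MQ}. To
return to $\hbar=0$, we use the d\'ecalage of \cite{BO} and M.~Saito's method of splitting
a lattice by an opposite filtration \cite{Sai}.

In Section~\ref{sec:app}, we give some applications. We do not treat intersections that
fail to be clean, and we make no claim about higher $A_\infty$ products.

\subsection*{Terminology and notations}

\subsubsection*{Coefficients}
We set $\KK=\CC((\hbar))$. Lagrangian submanifolds are closed, complex and embedded in a
holomorphic symplectic manifold $(X,\omega)$ of dimension $2n$.

\subsubsection*{Signs}
Morphisms are composed from left to right. Graded objects, including local systems placed
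in a nonzero degree, obey the Koszul rule. In formulas, the symbol $\pm$ denotes a sign
that depends only on the ranks of the bundles involved.

\subsubsection*{Clean intersections}
Submanifolds meet \emph{cleanly} if their intersection is smooth and its tangent spaces
are the intersections of their tangent spaces. A \emph{clean triple} is a triple of
Lagrangians whose three double intersections and whose triple intersection are clean. The
locally constant function $c_{ij}$ is the codimension of $L_{ij}$ in $L_i$.

\subsubsection*{Linear Hamiltonians}
For a vector $v$ in a symplectic vector space, we write $\hat v=\omega(v,-)$. The Poisson
bracket is normalized by $\{\hat v,\hat v'\}=\omega(v,v')$.

\section{Preliminaries}

\subsection{Triples of Lagrangian subbundles}\label{sec:linear}

Let $E$ be a smooth complex symplectic vector bundle of rank $2n$. Let $E_0,E_1,E_2$ be
Lagrangian subbundles whose intersections $E_{ij}$ and $E_{012}$ have constant rank.

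\begin{lemma}\label{lem:split}
The triple is an orthogonal sum of triples $E^z,E^a,E^b,E^r,E^w$ with the following
properties. In $E^z$, the three Lagrangians coincide. In $E^a$, $E^b$, and $E^r$, we have
respectively $E_0=E_1$, $E_1=E_2$, and $E_0=E_2$, and the third Lagrangian is transverse
to the other two. In $E^w$, they are pairwise transverse.
\end{lemma}

\begin{proof}
The sum of $E_{012}$ and an isotropic subbundle dual to it splits off compatibly with the
three Lagrangians. We may thus assume $E_{012}=0$. If $\{i,j,k\}=\{0,1,2\}$, then $E_k$
contains a subbundle dual to $E_{ij}$, and the sum of these two splits off as well. After
three such steps, the remaining Lagrangians are pairwise transverse.
\end{proof}

We write $2z,2a,2b,2r,2w$ for the ranks of the summands. Then
$c_{01}+c_{12}-c_{02}=2r+w$. \emph{Wall's bundle} is
\[ W=\frac{E_1\cap(E_0+E_2)}{E_{01}+E_{12}}\cong E_1^w . \]
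It carries the nondegenerate symmetric form $(u_1+u_1',u_2+u'_2)\mapsto\omega(u_1,u_2')$,
where $u_\mu\in E_0$ and $u'_\mu\in E_2$. Hence $\det W$ is flat, with a local system
$\ori(W)$ of flat sections. We denote by $e(W)\in H^w(\ori(W))$ the class of
$\Pf(R/2\pi)$, where $R$ is the curvature of an orthogonal connection. It is the Euler
class of a real form of $W$, and it vanishes when $w$ is odd.

Set $\lambda_{ij}=\det(E_i/E_{ij})$. Let $A$ and $B$ be generators of $\det E_0^a$ and
$\det E_0^b$. Choose bases $e_\mu$ of $E_0^r$ and $f_\mu$ of $E_1^r$ with
$\omega(e_\mu,f_\nu)=\delta_{\mu\nu}$. Choose an orthonormal basis $u_\mu+u'_\mu$ of
$E_1^w$, and put $U=\bigwedge u_\mu$ and $T=\bigwedge(u_\mu+u_\mu')$. Consider the
generators
\begin{equation}\label{eq:gen}
\alpha_0=B\,U\,e_r\cdots e_1\in\lambda_{01},\qquad
\beta_0=f_1\cdots f_r\,T\,A\in\lambda_{12}.
\end{equation}
We define an isomorphism
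\[ \delta:\lambda_{01}\otimes\lambda_{12}\otimes\det W\to\lambda_{02},\qquad
\delta(\alpha_0\otimes\beta_0\otimes T)=B\,U\,A . \]
It is visibly independent of the bases. It is also independent of the decomposition, since
two decompositions differ by a unipotent automorphism of the triple.

\subsection{Darboux charts for clean triples}

\begin{lemma}\label{lem:darboux}
Near each point of $L_0\cap L_1\cap L_2$, a clean triple is linear in suitable Darboux
coordinates.
\end{lemma}

\begin{proof}
For two Lagrangians, this is classical \cite[\S21.2]{Hor}. By Lemma~\ref{lem:split}, we
may therefore choose Darboux coordinates $(x,\xi)$, divided into five blocks, such that
\begin{gather*}
L_0=\{\xi=0\},\qquad L_2=\{\xi_z=\xi_r=0,\ x_a=x_b=x_w=0\},\\
T_0L_1=\{\xi_z=\xi_a=0,\ x_r=x_b=0,\ \xi_w=x_w\}.
\end{gather*}
Note that $L_2$ is the conormal bundle of $L_{02}\subset L_0$, and that $L_{01}$ and
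$L_{02}$ meet cleanly. After a point transformation tangent to the identity and preserving
$L_{02}$, we may assume $L_{01}=\{x_r=x_b=x_w=0\}\subset L_0$.

The functions $(x_z,\xi_r,x_a,\xi_b,x_w)$ are coordinates on $L_1$. In terms of them,
$L_1$ has a generating function $F=\frac12x_w^2+G$ with $G\in\mathfrak m^3$, where
$\mathfrak m$ is the maximal ideal at the origin. We have
$L_{01}=\{\xi_r=\xi_b=x_w=0\}$, and $F$ and $dF$ vanish there. The submanifold $L_{12}$ is
contained in $\{\xi_r=x_a=x_w=0\}$ and has the same dimension, so the two are equal. On
it, $F_{x_z}=\xi_z=0$ and $F_{\xi_b}=-x_b=0$, so $F$ vanishes. It follows that
\[ G\in J:=(\xi_r,\ x_a\xi_b,\ x_w\xi_b,\ x_wx_w), \]
where all products of coordinates from the indicated blocks are meant.

Let $L^t$ be the Lagrangian generated by $\frac12x_w^2+tG$. The ideal $I$ of $L_0\cup L_2$
contains $\xi_r$, $x_a\xi_b$, $x_w\xi_b$, and $x_w\xi_w$. On $L^t$, we have
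\[ \xi_w=x_w+tG_{x_w}\equiv x_w \pmod{(\xi_r,\xi_b)+\mathfrak m\,(x_w)}. \]
By Nakayama's lemma, these elements of $I$ generate $J$ on $L^t$. Thus $G=H_t|_{L^t}$ for
some $H_t\in I$, depending smoothly on $t\in[0,1]$ and vanishing to second order at the
origin. The Hamiltonian flow of $H_t$, taken with the appropriate sign, fixes the origin
and preserves $L_0$ and $L_2$. By the Hamilton--Jacobi equation, it carries the linear
Lagrangian $L^0$ to $L^1=L_1$.
\end{proof}

Let $Z$ be a component of the triple intersection. Put $E=T_X|_Z$ and $E_i=T_{L_i}|_Z$.

\begin{lemma}\label{lem:charts}
There exist a bundle of balls $\cN\subset E$ and a smooth map $\phi:\cN\to X$ such that,
for each $s\in Z$, the restriction $\phi_s$ to the fiber is a holomorphic symplectic
embedding with $\phi_s(0)=s$, $d\phi_s(0)=\mathrm{id}$, and
$\phi_s^{-1}(L_i)=E_i\cap\cN_s$.
\end{lemma}

\begin{proof}
In a chart given by Lemma~\ref{lem:darboux}, we can take $\phi_s(v)=s+v$. Two such local
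families differ by a family of germs $\chi_s$ of symplectomorphisms of $E_s$ tangent to
the identity. A germ $\chi$ of this kind corresponds to a unique function $P$ vanishing to
third order, through the relation $\chi(v)-v=X_P\big(\frac12(\chi(v)+v)\big)$, where $X_P$
is the Hamiltonian vector field. It preserves $E_i$ if and only if $P|_{E_i}=0$. This
condition is linear, so we may multiply $P_s$ by a cut-off function of $s$. The local
families can thus be patched successively over a locally finite cover of $Z$.
\end{proof}

\subsection{DQ-algebroids and simple modules}\label{sec:DQ}

We refer to \cite{KS12} for this material. A \emph{DQ-algebroid} $\cA$ on $X$ is given by
an open cover $(X_k)$ and the following data. On $X_k$, there is a star algebra
$\cA_k=(\cO\hb,\star_k)$ quantizing $\omega$. On double overlaps, there are isomorphisms
$g_{kl}\equiv\mathrm{id}$ modulo $\hbar$. On triple overlaps, there are units
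$u_{klm}\equiv1$ satisfying $g_{kl}g_{lm}=\Ad(u_{klm})g_{km}$ and the usual cocycle
condition. A module is a family of $\cA_k$-modules with semilinear isomorphisms $h_{kl}$
such that $h_{kl}h_{lm}=u_{klm}h_{km}$. We write $\cW=\cA[\hbar^{-1}]$.

A coherent module $\cL$ is \emph{simple along} a Lagrangian $L$ if it has no
$\hbar$-torsion and $\cK=\cL/\hbar\cL$ is a line bundle on $L$. For a linear Lagrangian
$V'$, the \emph{standard module} is the quotient of the Moyal algebra by the left ideal
generated by the $\hat v$ with $v\in V'$.

The following facts hold on a ball centered at the origin of a symplectic vector space.
\begin{enumerate}
\item[(Q1)] Every star algebra quantizing $\omega$ is isomorphic to the Moyal algebra, by
an isomorphism equal to the identity modulo $\hbar$.
\item[(Q2)] The center of the Moyal algebra is $\CC\hb$. Its automorphisms equal to the
identity modulo $\hbar$ are inner, and its derivations are of the form $\ad(f/\hbar)$.
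\item[(Q3)] Every simple module along a linear Lagrangian is isomorphic to the standard
module, whose endomorphism ring is $\CC\hb$.
\end{enumerate}
They are proved order by order in $\hbar$ with the Poincar\'e lemma on the ball. They
therefore remain true with smooth parameters, the constants being replaced by smooth
functions of the parameters.

\begin{lemma}\label{lem:localext}
Let $\cL_i$ and $\cL_j$ be simple along Lagrangians that meet cleanly. Locally on
$L_{ij}$,
\[ R\sHom_\cA(\cL_i,\cL_j)\simeq\big(\Omega^\bullet_{L_{ij}}\hb,\hbar d\big)[-c_{ij}], \]
and this isomorphism is $\cO$-linear modulo $\hbar$.
\end{lemma}

\begin{proof}
We may assume that the Lagrangians are linear and the modules standard. Resolve $\cL_i$ by
the Koszul complex of the commuting elements $\hat v$, $v\in L_i$. Write
$\cL_j=\cO_{L_j}\hb$. Then $\hat v$ acts as $\hbar\partial_v$ for $v\in L_{ij}$, while a
complement of $L_{ij}$ in $L_i$ acts by multiplication by the equations of $L_{ij}$ in
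$L_j$.
\end{proof}

Consequently, $O_{ij}=\sExt_\cA^{c_{ij}}(\cL_i,\cL_j)$ is a local system of free
$\CC\hb$-modules of rank one. We place it in degree $c_{ij}$, so that
\[ R\sHom_\cW\big(\cL_i[\hbar^{-1}],\cL_j[\hbar^{-1}]\big)\simeq O_{ij}[\hbar^{-1}]. \]
Its reduction $O_{ij}/\hbar$ is a flat structure on the line bundle
\begin{equation}\label{eq:D}
D_{ij}=\sExt_{\cO}^{c_{ij}}(\cK_i,\cK_j)
=\lambda_{ij}\otimes(\cK_i\otimes\det T_{L_i})^{-1}\otimes(\cK_j\otimes\det T_{L_j}).
\end{equation}
Here the identification is given by the Koszul resolutions. Over a triple intersection,
$\delta$ induces an isomorphism $D_{01}\otimes D_{12}\otimes\det W\to D_{02}$, which we
also denote by $\delta$.

\section{Composition theorem for clean triples}

\subsection{Statements of main theorems}

For a component $Z$ of a clean triple intersection with $w$ even, we set
\[ c_Z=\pm(2\pi\sqrt{-1})^{r}(2\pi)^{w/2}. \]
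The sign depends only on the ranks and is the one produced by Proposition~\ref{prop:linear}.
The main result of the paper is the following.

\begin{theorem}[Composition theorem]\label{thm:main}
Let $\cA$ be a DQ-algebroid on $X$, and let $\cL_0,\cL_1,\cL_2$ be simple modules along a
clean triple. For each component $Z$ of $L_0\cap L_1\cap L_2$ with $w$ even, there is an
isomorphism of local systems on $Z$
\[ \vartheta_Z:O_{01}\otimes O_{12}\otimes\ori(W)\to O_{02}, \]
equal to $c_Z\delta$ modulo $\hbar$, such that the composition of morphisms of
$\cW$-modules is given by
\begin{equation}\label{eq:main}
x\cdot x'=\sum_{Z,\ w\text{ even}}\hbar^{-r-\frac w2}\,
\iota_{Z*}\,\vartheta_Z\big(x|_Z\cup x'|_Z\cup e(W)\big).
\end{equation}
Here $x\in H^\bullet(L_{01},O_{01}[\hbar^{-1}])$ and
$x'\in H^\bullet(L_{12},O_{12}[\hbar^{-1}])$. The formula holds already for the underlying
morphism in the derived category of sheaves on $X$.
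\end{theorem}

Now suppose that $\cK_i=K_{L_i}^{1/2}$. By \eqref{eq:D},
\[ D_{ij}^{\otimes2}=\det(T_{L_i}/T_{L_{ij}})\otimes\det(T_{L_j}/T_{L_{ij}}), \]
and this bundle is trivialized by $\omega$. Hence $D_{ij}$ has a flat structure
$\ori_{ij}$ with monodromy in $\{1,-1\}$, which we place in degree $c_{ij}$. On
$\bigoplus_{i,j}H^\bullet(L_{ij},\ori_{ij})$, we define the \emph{convolution product}
\[ x*x'=\sum_{Z,\ w\text{ even}}x*_Zx',\qquad
x*_Zx'=c_Z\,\iota_{Z*}\,\delta\big(x|_Z\cup x'|_Z\cup e(W)\big). \]

\begin{theorem}[Kontsevich--Duflo type theorem for Lagrangians]\label{thm:KD}
Let $L_1,\dots,L_m$ be compact K\"ahler Lagrangian submanifolds of $X$, with chosen square
roots of their canonical bundles. Assume that their double and triple intersections are
clean. Then there is an isomorphism of graded algebras
\[ \bigoplus_{i,j}\Ext^\bullet_{\cO_X}\big(K_{L_i}^{1/2},K_{L_j}^{1/2}\big)\cong
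\Big(\bigoplus_{i,j}H^\bullet(L_{ij},\ori_{ij}),\ *\Big) \]
which respects the summands indexed by $(i,j)$.
\end{theorem}

\subsection{Fiberwise Koszul resolutions}\label{sec:fiberwise}

Let $S$ be a connected smooth manifold, and let $p:E\to S$ carry a triple as in
Section~\ref{sec:linear}. Fix a decomposition as in Lemma~\ref{lem:split}. Fix also a
symplectic connection $\nabla$ that preserves the three Lagrangians and the five summands,
and let $R$ be its curvature. Let $\Omega^\bullet$ be the sheaf of Laurent series in
$\hbar$ whose coefficients are smooth forms on $S$.

A \emph{linear datum} consists of the above, together with a form $\theta\in\Omega^2$ and
invertible $\Omega^0$-modules $\ell_0,\ell_1,\ell_2$ with connections of curvature
\begin{equation}\label{eq:curv}
\theta+\tfrac12\tr(R|_{E_i}).
\end{equation}

Let $\sW^\bullet$ be the sheaf on $E$ of Laurent series whose coefficients are forms on
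$S$ with values in fiberwise holomorphic functions. We give it the fiberwise Moyal
product. Choose local frames $v_\mu$ and $v^\mu$ of $E$ with
$\omega(v^\mu,v_\nu)=\delta^\mu_\nu$. Then $\nabla$ acts on $\sW^\bullet$ as a derivation,
and
\[ \nabla^2=\ad\hat R,\qquad
\hat R=\frac1{2\hbar}\sum_{\mu,\nu}\omega(Rv^\mu,v^\nu)\,\hat v_\mu\hat v_\nu . \]
A \emph{curved module} is a graded $\sW^\bullet$-module with an operator of degree one
that satisfies the Leibniz rule with respect to $\nabla$ and whose square is left
multiplication by $\hat R+\theta$. The $\sW^\bullet$-linear maps between two curved
modules form a complex of sheaves.

Let $\mathrm{Cl}$ be the graded $\Omega^\bullet$-algebra generated by elements $\gamma(v)$
of degree one, linear in $v\in E$, subject to the relations
\begin{equation}\label{eq:cliff}
\gamma(v)\gamma(v')+\gamma(v')\gamma(v)=\hbar^{-1}\omega(Rv,v').
\end{equation}
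By the Bianchi identity, $\nabla$ acts on $\mathrm{Cl}$. Since $R$ preserves $E_i$, the
elements of $\gamma(E_i)$ anticommute. The spinor module
$\Sigma_i=\mathrm{Cl}/\mathrm{Cl}\,\gamma(E_i)$ is therefore locally free over
$\Omega^\bullet$. It is filtered by the number of generators, with associated graded
$\Omega^\bullet\otimes\Lambda(E/E_i)$. On $\sW^\bullet\otimes_{\Omega^\bullet}\Sigma_i$,
consider the operator
\[ \Theta(f\otimes s)=\sum_\mu f\hat v_\mu\otimes\gamma(v^\mu)s, \]
with the Koszul sign understood. Let $M_i=\sW^\bullet/\sW^\bullet\hat E_i$ be the family
of standard modules. Projection onto the top exterior power defines a surjection
\[ \varepsilon:(\sW^\bullet\otimes\Sigma_i)[n]\to M_i\otimes\det E_i^\vee . \]

\begin{lemma}\label{lem:koszul}
We have $(\nabla+\Theta)^2=\hat R-\frac12\tr(R|_{E_i})$ and
$\varepsilon(\nabla+\Theta)=\nabla\varepsilon$. Modulo $\Omega^{>0}$, the map
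$\varepsilon$ is the Koszul resolution.
\end{lemma}

\begin{proof}
The operators $\nabla$ and $\Theta$ anticommute. Separating $\hat v_\mu\hat v_\nu$ into
its symmetric and skew parts, we obtain
\[ \Theta^2(f\otimes s)=f\hat R\otimes s+f\otimes\sigma s,\qquad
\sigma=\frac\hbar2\sum_\mu\gamma(v_\mu)\gamma(v^\mu). \]
Hence $(\nabla+\Theta)^2$ is the sum of left multiplication by $\hat R$ and the operator
$\nabla^2+\sigma$ on $\Sigma_i$. Relation \eqref{eq:cliff} gives
$[\sigma,\gamma(v)]=-\gamma(Rv)$, so $\nabla^2+\sigma$ commutes with $\mathrm{Cl}$.

Choose the frame so that $v_1,\dots,v_n$ span $E_i$ and the other vectors span a
Lagrangian complement. Then $v^\mu\in E_i$ for $\mu>n$, and
\[ (\nabla^2+\sigma)\cdot1=\frac12\sum_{\mu\leqslant n}\omega(Rv_\mu,v^\mu)
=-\frac12\tr(R|_{E_i}). \]
This proves the first identity. For $\mu\leqslant n$, the element $\hat v_\mu$ kills the
generator of $M_i$. For $\mu>n$, the operator $\gamma(v^\mu)$ lowers the filtration of
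$\Sigma_i$. Thus $\varepsilon\Theta=0$. Finally, the terms with $\mu>n$ vanish modulo
$\Omega^{>0}$, and the remaining ones form the Koszul differential.
\end{proof}

By \eqref{eq:curv}, the objects
\[ P_i=(\sW^\bullet\otimes\Sigma_i\otimes\ell_i)[n]
\quad\text{and}\quad M_i\otimes\det E_i^\vee\otimes\ell_i \]
are curved modules. We set $\cH_{ij}=\sHom(P_i,P_j)$.

Let $\alpha$ be a section of $\lambda_{ij}$. Lift it to a wedge product of vectors in
$E_i$, and let $\gamma(\alpha)$ be the product of the corresponding generators. The
element $\gamma(\alpha)\cdot1\in\Sigma_j$ does not depend on the lift and is killed by
$\gamma(E_i)$. It therefore defines a $\mathrm{Cl}$-linear map $\Sigma_i\to\Sigma_j$,
which commutes with $\Theta$. We obtain a chain map
\[ \psi:p^{-1}\big(\Omega^\bullet\otimes\lambda_{ij}\otimes\ell_i^{-1}\otimes\ell_j\big)
[-c_{ij}]\to\cH_{ij}. \]
The connection on $\lambda_{ij}\otimes\ell_i^{-1}\otimes\ell_j$ is flat by
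\eqref{eq:curv}, because $E_i/E_{ij}$ and $E_j/E_{ij}$ are dual. Let $\fo_{ij}$ be its
$\KK$-local system of flat sections, placed in degree $c_{ij}$.

\begin{lemma}\label{lem:psi}
The complex $\cH_{ij}$ is acyclic outside $E_{ij}$, and $\psi$ is a quasi-isomorphism at
the points of $E_{ij}$. Hence $\cH_{ij}\simeq(p^{-1}\fo_{ij})_{E_{ij}}$.
\end{lemma}

\begin{proof}
Filter by the degree of forms. The associated graded of $\cH_{ij}$ is the complex of maps
between the fiberwise Koszul resolutions, tensored with $\Omega^\bullet$. By
Lemma~\ref{lem:localext} with parameters and the Poincar\'e lemma, its cohomology is
supported on $E_{ij}$ and is locally free of rank one over $p^{-1}\Omega^\bullet$. In the
model of that lemma, $\psi(\alpha)$ is a nonzero constant function on $E_{ij}$, so it is a
generator.
\end{proof}

\subsection{Explicit formula for the fiberwise composition}

Let $N=E_{02}/E_{012}\cong E_0^r$. The isomorphism $\delta$ is compatible with the
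connections. It identifies $\fo_{01}^{-1}\otimes\fo_{12}^{-1}\otimes\fo_{02}$ with
$\ori(W)\otimes\KK$, up to the degree. By Lemma~\ref{lem:psi} and the Thom isomorphism,
the composition $\cH_{01}\otimes\cH_{12}\to\cH_{02}$ is determined by a class
\[ \kappa\in H^{2r+w}_{E_{012}}\big(E_{02},\ori(W)\otimes\KK\big)
\cong H^w\big(S,\ori(W)\otimes\KK\big). \]
In other words, it consists of restriction to $E_{012}$, multiplication by $\kappa$, and
the Gysin map.

\begin{proposition}\label{prop:linear}
We have $\kappa=0$ if $w$ is odd. If $w$ is even, then
\[ \kappa=\pm(2\pi\sqrt{-1})^r(2\pi)^{w/2}\,\hbar^{-r-\frac w2}\,e(W). \]
\end{proposition}

\begin{proof}
We first compute $\gamma(\alpha_0)\gamma(\beta_0)\cdot1\in\Sigma_2$ for the generators
\eqref{eq:gen}. Elements coming from different summands anticommute, so the summands can
be treated separately.

In $E^r$, the elements $\gamma(e_\mu)$ kill $1$. Therefore
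\[ \gamma(e_r)\cdots\gamma(e_1)\gamma(f_1)\cdots\gamma(f_r)\cdot1
=\det\big(\hbar^{-1}\omega(Re_\mu,f_\nu)\big)=\hbar^{-r}\det(R|_N). \]
In $E^w$, the elements $\gamma(u'_\mu)$ kill $1$, and the summand of $\Sigma_2$ is the
exterior algebra on the $\gamma(u_\mu)$. Multiplication by $\gamma(U)$ kills all of
$\gamma(T)\cdot1$ except its scalar term. This term vanishes if $w$ is odd. If $w$ is
even, Wick's formula shows that it is
\[ \Pf\big(\hbar^{-1}\omega(Ru'_\mu,u_\nu)\big)=\pm\hbar^{-w/2}\Pf(R|_W). \]
With the convention that the Pfaffian vanishes for odd $w$, we obtain the identity of
cochains
\begin{equation}\label{eq:cochain}
\psi(\alpha_0)\cdot\psi(\beta_0)
=\pm\hbar^{-r-\frac w2}\det(R|_N)\Pf(R|_W)\,\psi(B\,U\,A).
\end{equation}

Let $\kappa_0$ be the class claimed in the statement. Forgetting the support of the
composition class and restricting it to the zero section gives $c_r(N)\cup\kappa$. On the
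other hand, $\psi$ is defined on the whole de Rham complex of $\fo_{02}$, so this
restriction is the de Rham class of the coefficient in \eqref{eq:cochain}. By Chern--Weil
theory,
\begin{equation}\label{eq:euler}
c_r(N)\cup\kappa=c_r(N)\cup\kappa_0 .
\end{equation}

It remains to cancel $c_r(N)$. Pull the linear datum back to $S\times\PP^d$, where
$d\geqslant r+w$. Twist $E_0^r$ by $\cO(2)$ and $E_1^r$ by $\cO(-2)$. Twist $\ell_0$ and
$\ell_2$ by $\cO(r)$, and $\ell_1$ by $\cO(-r)$. Condition \eqref{eq:curv} still holds, so
we obtain a new linear datum, with a class $\kappa'$. Restriction to
$S\times\{\mathrm{pt}\}$ commutes with composition and with $\psi$, so it takes $\kappa'$
to $\kappa$. If $h$ denotes the hyperplane class, then $c_r(N\boxtimes\cO(2))$ is a
polynomial in $h$ with leading term $(2h)^r$. Multiplication by it is injective on
cohomology of degree $w$. Equation \eqref{eq:euler} for the new datum now gives
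$\kappa'=\kappa_0$, and hence $\kappa=\kappa_0$.
\end{proof}

\subsection{Fedosov resolution along the triple intersection}

We return to the setting of Theorem~\ref{thm:main}. Take $S=Z$, $E=T_X|_Z$, and
$\phi:\cN\to X$ as in Lemma~\ref{lem:charts}. Choose a decomposition and a connection as
in Section~\ref{sec:fiberwise}.

\begin{proposition}\label{prop:fedosov}
After shrinking $\cN$, these choices extend to a linear datum for which there are
isomorphisms
\[ \phi^{-1}R\sHom_\cW\big(\cL_i[\hbar^{-1}],\cL_j[\hbar^{-1}]\big)\simeq\cH_{ij}|_\cN \]
compatible with composition.
\end{proposition}

\begin{proof}
\emph{Step 1: the resolution.}
The map $(p,\phi):\cN\to Z\times X$ is an open embedding. Let $\cR$ be the restriction to
$\cN$ of the dg algebroid of smooth forms on $Z$ with values in $\cW$. Its differential
$d$ is the de Rham differential along $Z$ at a fixed point of $X$; this is the Fedosov
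connection. In the same way, $\cL_i[\hbar^{-1}]$ gives a dg $\cR$-module $N_i$.

By the Poincar\'e lemma, $\phi^{-1}\cW\to\cR$ and $\phi^{-1}\cL_i[\hbar^{-1}]\to N_i$ are
quasi-isomorphisms. The modules $\cL_i$ locally have finite free resolutions. Hence the
left-hand side of the proposition is $R\sHom_\cR(N_i,N_j)$, compatibly with composition.

\emph{Step 2: trivializing the algebroid.}
Choose a locally finite cover $(Z_k)$ of $Z$ and shrink $\cN$ so that $\phi(\cN|_{Z_k})$
lies in a chart $X_k$ of $\cA$. By (Q1) with parameters, we may identify the graded
algebra $\cR_k$ with $\sW^\bullet$ over $Z_k$. By (Q2), we then have
$g_{kl}=\Ad(s_{kl})$ for some units $s_{kl}$. For any $\cR$-module, the gluing maps
$h'_{kl}=s_{kl}^{-1}h_{kl}$ are $\sW^\bullet$-linear, and
\[ h'_{kl}h'_{lm}=c_{klm}h'_{km},\qquad c_{klm}=s_{lm}^{-1}s_{kl}^{-1}u_{klm}s_{km}. \]
The element $c_{klm}$ is central, so it is a function on $Z$, and it does not depend on
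the module.

By (Q3), the sheaves
\[ \ell_i=\sHom^0_{\sW^\bullet}\big(M_i\otimes\det E_i^\vee,\,N_i\big) \]
are line bundles on $Z$ twisted by the cocycle $c$. They contain lattices defined by the
$\cL_i$. After refining the cover, local generators of $\ell_0$ exhibit $c$ as a
coboundary. We may thus rescale the $s_{kl}$ so that $c=1$. Graded $\cR$-modules are then
the same as graded $\sW^\bullet$-modules, and $N_i=M_i\otimes\det E_i^\vee\otimes\ell_i$.

\emph{Step 3: removing the nonlinear part of the connection.}
By (Q2), the differential of $\cR_k$ is $\nabla+\ad\rho_k$ for some $\rho_k\in\sW^1$. For
a dg $\cR$-module with local differentials $d_k$, the operators $d_k-\rho_k$ satisfy the
Leibniz rule with respect to $\nabla$. On overlaps, they differ by left multiplication by
elements $\theta_{kl}$ that do not depend on the module. These elements are central, so
they form a cocycle of $1$-forms on $Z$. Using a partition of unity to modify the $\rho_k$
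by central forms, we may assume $\theta_{kl}=0$.

We thus obtain a global operator on every module. Its square is left multiplication by
$-d\rho_k+\rho_k^2$. This element does not depend on the module, and its adjoint action is
$\nabla^2$. It is therefore equal to $\hat R+\theta$ for some $\theta\in\Omega^2$.

Subtracting $\rho_k$ from two differentials does not change their commutator with a
$\sW^\bullet$-linear map. We have therefore identified dg $\cR$-modules with curved
modules on $\cN$, together with all their complexes of morphisms. The bundle $\ell_i$
inherits a connection, whose curvature is \eqref{eq:curv} by Lemma~\ref{lem:koszul}. This
is the required linear datum. We may now regard $\varepsilon:P_i\to N_i$ as a morphism of
dg $\cR$-modules.

\emph{Step 4: $P_i$ computes derived morphisms.}
Locally, choose a finite free resolution $F$ of $\cL_i[\hbar^{-1}]$, and put
$P_i'=\cR\otimes\phi^{-1}F$. Both $P_i$ and $P_i'$ are free of finite rank as graded
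modules. Modulo $\Omega^{>0}$, both are free resolutions of $N_i/\Omega^{>0}N_i$.
Filtering by the degree of forms, we see that
\[ \sHom(P,P')\to\sHom(P,N_i) \]
is a quasi-isomorphism for all $P,P'\in\{P_i,P_i'\}$. Hence $P_i$ and $P_i'$ are locally
homotopy equivalent over $N_i$. It follows that $\varepsilon$ is a quasi-isomorphism and
that $\sHom(P_i,-)$ preserves quasi-isomorphisms. Thus $\cH_{ij}=\sHom(P_i,P_j)$
represents $R\sHom_\cR(N_i,N_j)$, and composition of maps represents the Yoneda product.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Composition is a morphism
\[ O_{01}[\hbar^{-1}]\otimes O_{12}[\hbar^{-1}]\to O_{02}[\hbar^{-1}] \]
in the derived category, and its source is supported on the triple intersection. By the
Thom isomorphism, its restriction to a component $Z$ is given by a class in
\[ H^w\big(Z,\,O_{01}^{-1}\otimes O_{12}^{-1}\otimes O_{02}[\hbar^{-1}]\big). \]
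The map $\phi$ is a biholomorphism on each fiber and identifies $E_i$ with $L_i$. It
therefore pulls the Thom class of $Z\subset L_{02}$ back to the Thom class of
$E_{012}\subset E_{02}$. It is also the identity on the zero section. By
Proposition~\ref{prop:fedosov}, we have $O_{ij}[\hbar^{-1}]|_Z\cong\fo_{ij}$, and the
class in question is $\kappa$. Proposition~\ref{prop:linear} now gives \eqref{eq:main},
where $\vartheta_Z$ is the isomorphism induced by $c_Z\delta$ on the $\fo_{ij}$.

To identify $\vartheta_Z$ modulo $\hbar$, restrict the construction to the fiber over a
point $s\in Z$. The forms of positive degree disappear, and $P_i$ becomes the localization
of the Koszul resolution of $\cL_i$ in the chart $\phi_s$. Hence $\psi$ identifies the
stalk of $O_{ij}$ with the lattice in $\lambda_{ij}\otimes\ell_i^{-1}\otimes\ell_j$
defined by the $\cL_i$. Since $d\phi_s(0)=\mathrm{id}$, this identification reduces to
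\eqref{eq:D} modulo $\hbar$. Therefore $\vartheta_Z$ is an isomorphism of the lattices,
and its reduction is $c_Z\delta$. The proof of Theorem~\ref{thm:main} is complete.

\subsection{Homogeneity in $\hbar$}

From now on, we work under the hypotheses of Theorem~\ref{thm:KD}. We may replace $X$ by a
neighborhood of $\bigcup L_i$. We use the canonical quantization, through the following
known properties.

\begin{theorem}[\cite{Kas,PS,DS,DK,GS}]\label{thm:canonical}
Near $\bigcup L_i$, there exist a DQ-algebroid $\cA$ and simple modules $\cL_i$ with
$\cL_i/\hbar\cL_i\cong K_{L_i}^{1/2}$ which have the following properties.
\begin{enumerate}
\item The algebroid $\cW$ is contained in an algebroid $\cW\langle t\rangle$. Locally, the
latter is an Ore extension of $\cW$ by an element $t$ with $[t,f]=\hbar^2f'$ for all
$f\in\KK$. Two local choices of $t$ differ by a section of $\cW$. Each
$\cL_i[\hbar^{-1}]$ extends to a $\cW\langle t\rangle$-module.
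\item The local systems $O_{ij}$ have monodromy in $\{1,-1\}$.
\end{enumerate}
\end{theorem}

Indeed, $\bigcup L_i$ lifts to a Legendrian subvariety in a contactification of a
neighborhood \cite{DK}. This contact manifold carries Kashiwara's algebroid of
microdifferential operators \cite{Kas}, in which $\cW$ is the commutant of
$\partial_t=\hbar^{-1}$ \cite{PS}. The $\cL_i$ come from the simple microdifferential
modules of \cite{DS}. Property (2) is the case of clean intersections in the main theorem
of \cite{GS}; see also \cite{Ml24}.

On a compact complex manifold, a line bundle has at most one flat structure with finite
monodromy. Thus $O_{ij}/\hbar=\ori_{ij}$.

\begin{lemma}\label{lem:homog}
There are isomorphisms $O_{ij}\cong\ori_{ij}\otimes\CC\hb$, equal to the identity modulo
$\hbar$, under which
\[ x\cdot x'=\sum_Z\hbar^{-r-\frac w2}\,x*_Zx' \]
for all classes $x,x'$ with coefficients in the $\ori_{ij}$.
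\end{lemma}

\begin{proof}
Choose injective resolutions $I_i$ of the $\cL_i[\hbar^{-1}]$ over $\cW\langle t\rangle$.
They are injective over $\cW$, because $\cW\langle t\rangle$ is locally free over $\cW$.
The operator $[t,-]$ preserves $\sHom_\cW(I_i,I_j)$ and does not depend on the choice of
$t$. It is a derivation for composition, and it acts on scalars by
$\hbar^2\partial_\hbar$. In particular, it acts on $O_{ij}[\hbar^{-1}]$.

For a local generator $u$ of $O_{ij}$, write $[t,u]=\eta_{ij}u$ with $\eta_{ij}\in\KK$.
Multiplying $u$ by a unique element of $1+\hbar\CC\hb$, we can arrange that $\eta_{ij}$
has no terms of degree $\geqslant2$ in $\hbar$. The generators normalized in this way span
a $\CC$-local system $\fc_{ij}\subset O_{ij}$ that maps isomorphically onto $\ori_{ij}$.
The element $\eta_{ij}$ is then locally constant on $L_{ij}$.

In these terms, $\vartheta_Z=g\,c_Z\delta$ for some $g\in1+\hbar\CC\hb$. If $e(W)=0$, the
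component $Z$ does not contribute. Otherwise, set $f=\hbar^{-r-w/2}g$. The class of the
composition on $Z$ is $f\,c_Z\,e(W)$, and the derivation property gives
\[ \hbar^2f'=(\eta_{01}+\eta_{12}-\eta_{02})f . \]
Hence $\hbar^2g'/g$ has no terms of degree $\geqslant2$. This forces $g=1$.
\end{proof}

\subsection{The integral lattice}

Let $Y$ be a component of $L_{ij}$, and let $C=R\sHom_\cA(\cL_i,\cL_j)[c_{ij}]|_Y$. In
this subsection, $\ori_{ij}$ is placed in degree $0$. Hodge theory on a double cover gives
\[ H:=H^k(Y,\ori_{ij})=\bigoplus_pH^{p,k-p},\qquad F^p=\bigoplus_{p'\geqslant p}H^{p',k-p'}. \]
By Lemma~\ref{lem:homog}, we have $H^k(Y,C)[\hbar^{-1}]=H((\hbar))$.

\begin{lemma}\label{lem:lattice}
The module $H^k(Y,C)$ is free. As a lattice in $H((\hbar))$, it is equal to $g\Lambda_F$
for some $g\in1+\hbar\End(H)\hb$, where
$\Lambda_F=\bigoplus_p\hbar^{-p}H^{p,k-p}\hb$.
\end{lemma}

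\begin{proof}
Let $B^\bullet$ be the complex formed by the cohomology sheaves of $C/\hbar$, with the
Bockstein differential $\beta$. By Lemma~\ref{lem:localext}, the rule
\[ f_0\,df_1\cdots df_q\otimes u\mapsto f_0\,\beta(f_1\beta(\cdots\beta(f_qu))) \]
identifies the holomorphic de Rham complex of $\ori_{ij}$ with $B^\bullet$.

Represent $C$ by a complex without $\hbar$-torsion. For $p\geqslant0$, put
$m(q)=\max(0,q-p)$ and define a subcomplex $G_p\subset C$ by
\[ G_p^q=\{x\in\hbar^{m(q)}C^q:\ dx\in\hbar^{m(q+1)}C^{q+1}\}. \]
Its $q$-th cohomology sheaf is the quotient of that of $C$ by its
$\hbar^{m(q)-m(q-1)}$-torsion. The construction therefore preserves quasi-isomorphisms
(compare \cite[\S8]{BO}), and it can be examined in the local model of
Lemma~\ref{lem:localext}. There, $G_p^q=\hbar^{m(q)}\Omega^q_Y\hb$. We find that
$G_0\simeq O_{ij}$, and that $G_p\simeq C$ for $p\geqslant\dim Y$.

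Define a chain map $\pi_p:G_p\to B^{\geqslant p}$ by $\pi_p(\hbar^{q-p}y)=[y]$ in degree
$q\geqslant p$. The local model shows that $\pi_0$ induces $G_0/\hbar G_0\simeq B^\bullet$,
and that $\pi_p$ induces $G_p/G_{p-1}\simeq B^{\geqslant p}$ for $p\geqslant1$. It also
shows that the cohomology sheaves of $G_{p-1}/\hbar G_p$ are the $B^q$ with $q<p$.
Moreover, $\pi_0(\hbar^px)=\pi_p(x)$.

It follows that $H^\bullet(Y,G_p)$ is finitely generated, of rank
$\dim H^\bullet(Y,\ori_{ij})$, and that
\[ \dim H^\bullet(Y,G_p/\hbar G_p)\leqslant\sum_q\dim H^\bullet(Y,B^q)
=\dim H^\bullet(Y,\ori_{ij}). \]
By the universal coefficient theorem, $H^\bullet(Y,G_p)$ is free. The groups $H^k(Y,G_p)$
thus form an increasing sequence of lattices in $H((\hbar))$, which starts with $H\hb$.
The successive quotients are $H^k(Y,B^{\geqslant p})=F^p$.

Choose a basis $(e_\mu)$ of $H$ with $e_\mu\in H^{p_\mu,k-p_\mu}$. Choose
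$x_\mu\in H^k(Y,G_{p_\mu})$ with $\pi_{p_\mu}(x_\mu)=e_\mu$. Then
$\hbar^{p_\mu}x_\mu\in H\hb$ is congruent to $e_\mu$ modulo $\hbar$. By induction on $p$,
the elements $\hbar^{\max(0,p_\mu-p)}x_\mu$ form a basis of $H^k(Y,G_p)$. For large $p$,
this proves the lemma, with $g(e_\mu)=\hbar^{p_\mu}x_\mu$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:KD}}

Consider the algebras
\[ \Lambda=\bigoplus_{i,j}\Ext_\cA^\bullet(\cL_i,\cL_j)\ \subset\
\Lambda[\hbar^{-1}]=\bigoplus_{i,j}H^\bullet(L_{ij},\ori_{ij})((\hbar)). \]
Derived reduction modulo $\hbar$ takes $R\sHom_\cA(\cL_i,\cL_j)$ to
$R\sHom_\cO(K^{1/2}_{L_i},K^{1/2}_{L_j})$, compatibly with composition. Since $\Lambda$ is
free by Lemma~\ref{lem:lattice}, the algebra $\Lambda/\hbar\Lambda$ is the left-hand side
of the theorem.

The bundle $W$ is holomorphic, so $e(W)$ has Hodge type $(\frac w2,\frac w2)$. Indeed, on
the bundle of maximal isotropic subspaces of $W$, it becomes a top Chern class up to sign
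\cite{EG}. The Gysin map has type $(r,r)$. Hence $*_Z$ has type
$(r+\frac w2,r+\frac w2)$. By Lemma~\ref{lem:homog},
\[ \Lambda^-=\bigoplus_{i,j,p,q}\hbar^{-p}H^{p,q}(L_{ij},\ori_{ij})[\hbar^{-1}] \]
is a subalgebra of $\Lambda[\hbar^{-1}]$, and $\Lambda^-/\hbar^{-1}\Lambda^-$ is the
right-hand side of the theorem.

We claim that
\begin{equation}\label{eq:birkhoff}
\Lambda[\hbar^{-1}]=\Lambda\oplus\hbar^{-1}\Lambda^- .
\end{equation}
It suffices to check this on each summand $H((\hbar))$ of Lemma~\ref{lem:lattice}. Since
$g\equiv1$ modulo $\hbar$, Gaussian elimination gives $g=g_-g_+$ in $\mathrm{GL}(H\hb)$,
where $g_+$ preserves $F^\bullet$ and $g_--1$ strictly lowers the index $p$. The factor
$g_+$ preserves $\Lambda_F$, so the lattice is $g_-\Lambda_F$. Filter $H((\hbar))$ by the
subspaces $\bigoplus_{p'\leqslant p}H^{p',k-p'}((\hbar))$. Then $g_-$ acts trivially on
the graded pieces. On the $p$-th piece, $\Lambda$ and $\hbar^{-1}\Lambda^-$ induce the
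complementary subspaces $\hbar^{-p}H^{p,k-p}\hb$ and
$\hbar^{-p-1}H^{p,k-p}[\hbar^{-1}]$. This proves \eqref{eq:birkhoff}.

By \eqref{eq:birkhoff} and the same identity multiplied by $\hbar$, both algebra
homomorphisms
\[ \Lambda/\hbar\Lambda\longleftarrow\Lambda\cap\Lambda^-
\longrightarrow\Lambda^-/\hbar^{-1}\Lambda^- \]
are bijective. They preserve the degree and the summands indexed by $(i,j)$. This
concludes the proof of Theorem~\ref{thm:KD}.

\section{Applications}\label{sec:app}

\subsection{Pairs of Lagrangians}

If two Lagrangians meet cleanly, then every triple formed from them is clean and has
$W=0$. Theorem~\ref{thm:KD} implies the following.

\begin{corollary}
Let $L$ and $L'$ be compact K\"ahler Lagrangians that meet cleanly and whose canonical
bundles have square roots. The Yoneda algebra of $K_L^{1/2}\oplus K_{L'}^{1/2}$ is the sum
of $H^\bullet(L)$, $H^\bullet(L')$, and two shifted copies of
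$H^\bullet(L\cap L',\ori)$. The first two summands act on the last two by restriction.
Classes in the last two are multiplied by the cup product followed by the Gysin map into
$L$ or $L'$, up to the nonzero constants $c_Z$.
\end{corollary}

\subsection{Deformation invariance}

\begin{corollary}
Consider a family of configurations $(X,L_i,K_{L_i}^{1/2})$ as in Theorem~\ref{thm:KD},
over a connected base. Assume that the $L_i$ and their double and triple intersections are
smooth and proper over the base. Then the Yoneda algebras of $\bigoplus_iK_{L_i}^{1/2}$ in
any two fibers are isomorphic.
\end{corollary}

\begin{proof}
By Ehresmann's theorem, the groups $H^\bullet(L_{ij},\ori_{ij})$ form local systems on the
base. Restriction maps, Gysin maps, and the classes $e(W)$ are flat. The same holds for
$\delta$, since the bases of Section~\ref{sec:linear} show that its square is a constant
depending only on the ranks. Hence the convolution algebra is locally constant.
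\end{proof}

\subsection{Orthogonal bundles}

The factor $e(W)$ in \eqref{eq:main} cannot be omitted, and every orthogonal bundle occurs
as Wall's bundle.

\begin{example}
Let $(V,q)$ be a holomorphic orthogonal bundle on a complex manifold $Z$, and let $X$ be
the cotangent bundle of the total space of $V$. Let $L_0$ be the zero section, $L_1$ the
graph of $dq$, and $L_2$ the conormal bundle of $Z$. This is a clean triple, all of whose
intersections are equal to $Z$. We have $r=0$, and $W\cong V$ as orthogonal bundles. By
Theorem~\ref{thm:main}, composition of morphisms between simple modules along these
Lagrangians is the cup product multiplied by $e(V)$, up to an isomorphism of the
coefficients.

For instance, take $Z=\PP^1$ and $V=\cO(m)\oplus\cO(-m)$. The three canonical bundles have
square roots, so simple modules exist. Each of the three $\Ext$ spaces over $\cW$ is
$H^\bullet(\PP^1,\KK)$ shifted by $2$. The product of the generators of degree $2$ is a
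unit times $m/\hbar$ times the class of a point. The local geometry of the triple does not
depend on $m$, but this product is nonzero exactly when $m\neq0$.
\end{example}

\end{document}
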